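# A short elementary proof that all gaps of the almost Mathieu operator are open

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu and Yuan proved that all spectral gaps of the almost Mathieu operator are open when $\beta(\alpha)<\infty$ and $0<|\lambda|<e^{-C\beta(\alpha)}$. We give a short proof that covers every irrational $\alpha$ and every $\lambda\ne0$. From the theory of ergodic operators it uses only textbook properties of the density of states, including Aubry duality and the Thouless formula. It needs no localization theorem, reducibility, KAM scheme, large deviation estimate or continuity of the Lyapunov exponent.

## 1. Introduction

Fix an irrational $\alpha$. For real $\lambda$ and $\theta$, define on $\ell^2(\mathbb Z)$
$$(H_{\lambda,\theta}\psi)_j=\psi_{j+1}+\psi_{j-1}+2\lambda\cos 2\pi(\theta+j\alpha)\,\psi_j .$$
The spectrum $\Sigma_\lambda$ does not depend on $\theta$. A *gap* is a connected component of $\mathbb R\setminus\Sigma_\lambda$. The integrated density of states is
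$$N_\lambda(E)=\int_0^1\langle\delta_0,\mathbf 1_{(-\infty,E]}(H_{\lambda,\theta})\delta_0\rangle\,d\theta .$$

**Theorem.** *Let $\alpha$ be irrational and $\lambda\neq0$. If $E\in\Sigma_\lambda$ and $N_\lambda(E)\in\mathbb Z+\alpha\mathbb Z$, then $E$ is an endpoint of a gap.*

The main theorem of Liu and Yuan [LY] is this statement under the additional hypotheses $\beta<\infty$ and $|\lambda|<e^{-C\beta}$. Here $C$ is a large absolute constant, $\beta=\limsup q_n^{-1}\log q_{n+1}$, and $q_n$ are the continued fraction denominators of $\alpha$.

### Previous results

Earlier cases are due to Choi, Elliott and Yui [CEY], Puig [P], and Avila and Jitomirskaya [AJ1, AJ2]. The proof in [LY] goes through almost localization, quantitative duality, reducibility and a KAM step.

Avila, You and Zhou [AYZ1] proved the theorem for all irrational $\alpha$ and $|\lambda|\ne0,1$, using quantitative almost reducibility and a generalized Moser–Pöschel argument. Extensions to other potentials appear in [LXZ, G].

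The case $|\lambda|=1$ is treated in 2026 work of Borgnia and Faust [BF] and of Avila, You and Zhou [AYZ2]. Following [BF], Borgnia, Faust and Li [BFL] handle a unitary analogue. They combine almost reducibility with a monotonicity principle for gap heights, that is, for the maxima of the Lyapunov exponent on gaps.

The plan followed here is due to Riedel [R], who traces it to Helffer, Kerdelhué and Sjöstrand [HKS]:

1. Each gap opens at small coupling.
2. The Lyapunov exponent, as a function of coupling and energy, has no local maximum off the spectrum.
3. The Lyapunov exponent vanishes on the spectrum when $0<\lambda\le1$.

Riedel quotes the first step from [HKS]. He quotes the third from Bourgain and Jitomirskaya [BJ], whose proof uses large deviations and the avalanche principle. For the second he gives a long algebraic argument. The later literature, for example [AYZ1], continued to treat the problem as open.

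### What is new

The statement of the theorem is known. The contribution is a complete proof in which each of the three steps takes about a page or less.

* **Step 1** follows by telescoping the square of a Wronskian.
* **Step 2** follows from one summation by parts over the cone $|n|\ge|m|$ in $\mathbb Z^2$.
* **Step 3** follows from Cramer's rule, Bernstein's inequality and Montel's theorem. This removes the dependence on [BJ], which is an input to [LY], [AYZ1] and [R].

No result of the papers above is assumed, and all irrational frequencies are treated alike.

Step 2 is a form of height monotonicity, for which credit belongs to [BF, BFL]. I know [BF] and [AYZ2] only through the accounts in [BFL, GJY], and I claim no priority over them for the identity used in that step.

## 2. Standard facts

Let $(U\psi)_j=\psi_{j+1}$ and $(V\psi)_j=e^{2\pi ij\alpha}\psi_j$, so that $UV=e^{2\pi i\alpha}VU$. Put
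$$A=U+U^*,\qquad B=V+V^*,\qquad H_\lambda=H_{\lambda,0}=A+\lambda B .$$
The $C^*$-algebra $\mathcal A$ generated by $U$ and $V$ has the tracial state
$$\tau(X)=\lim_{n\to\infty}\frac1n\sum_{j=1}^n\langle\delta_j,X\delta_j\rangle .$$
It satisfies $\tau(U^mV^n)=0$ unless $m=n=0$. We use three classical facts [AS, CS]; see also [CFKS, Chapters 9 and 10].

**Density of states.** The measure $dN_\lambda$ has support $\Sigma_\lambda$, and $\int f\,dN_\lambda=\tau(f(H_\lambda))$ for continuous $f$.

**Aubry duality.** For $\lambda>0$ we have $N_\lambda(E)=N_{1/\lambda}(E/\lambda)$. This comes from the $\tau$-preserving automorphism $U\mapsto V$, $V\mapsto U^*$.

**Thouless formula.** Let
$$T_n(\theta)=S(\theta+(n-1)\alpha)\cdots S(\theta),\qquad S(\theta)=\begin{pmatrix}E-2\lambda\cos2\pi\theta&-1\\1&0\end{pmatrix}.$$
Then for all real $\lambda$ and $E$,
$$L(\lambda,E):=\int\log|t-E|\,dN_\lambda(t)=\lim_{n\to\infty}\frac1n\int_0^1\log\|T_n(\theta)\|\,d\theta\ \ge 0 .$$

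We record some immediate consequences. By duality,
$$L(1/\lambda,E/\lambda)=L(\lambda,E)-\log\lambda\qquad(\lambda>0). \tag{1}$$
The function $L$ is jointly upper semicontinuous, because it is the infimum over $\varepsilon>0$ of the continuous functions $\frac12\tau\big(\log((H_\lambda-E)^2+\varepsilon)\big)$.

Consider the open set
$$\mathcal G=\{(\lambda,E):\lambda>0,\ E\in\mathbb R\setminus\Sigma_\lambda\}.$$
On $\mathcal G$ the projection $\mathbf 1_{(-\infty,E]}(H_\lambda)$ lies in $\mathcal A$ and is norm continuous. Nearby projections in $\mathcal A$ are unitarily equivalent in $\mathcal A$, so **$N_\lambda(E)$ is locally constant on $\mathcal G$**.

On $\mathcal G$ the function $L=\tau(\log|H_\lambda-E|)$ is smooth. With $R=(H_\lambda-E)^{-1}$, the holomorphic functional calculus and the cyclicity of $\tau$ give
$$\partial_EL=-\tau(R),\qquad\partial_\lambda L=\tau(RB),\qquad\partial_E^2L=-\tau(R^2)<0. \tag{2}$$
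A nonnegative, strictly concave function on an open interval is positive. Hence **$L>0$ on $\mathcal G$**.

## 3. Proof of the theorem from three lemmas

**Lemma 1.** *Let $r\in(0,1)\cap(\mathbb Z+\alpha\mathbb Z)$. For every sufficiently small $\lambda>0$ there is a real $E\notin\Sigma_\lambda$ with $N_\lambda(E)=r$.*

**Lemma 2.** *At every point of $\mathcal G$ where $\partial_EL=0$, we have $\partial_\lambda L\ge0$.*

**Lemma 3.** *If $0<\lambda\le1$ and $E\in\Sigma_\lambda$, then $L(\lambda,E)=0$.*

*Proof of the theorem.* By duality and the identity $H_{-\lambda,\theta}=H_{\lambda,\theta+1/2}$, it suffices to treat a coupling $\lambda_1\in(0,1]$. Let $E_1\in\Sigma_{\lambda_1}$ and $r=N_{\lambda_1}(E_1)\in\mathbb Z+\alpha\mathbb Z$.

It is enough to find $E\notin\Sigma_{\lambda_1}$ with $N_{\lambda_1}(E)=r$. The open interval between $E$ and $E_1$ then has $dN_{\lambda_1}$-measure zero. It therefore misses the spectrum, and $E_1$ is an endpoint of the gap containing $E$.

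If $r=0$ or $r=1$, take $E=-5$ or $E=5$ respectively. Otherwise let
$$\Omega=\{(\lambda,E)\in\mathcal G:N_\lambda(E)=r\},$$
which is open, and let $K$ be the closure of $\Omega\cap\{\lambda\le\lambda_1\}$. The set $K$ lies in $[0,\lambda_1]\times[-4,4]$ and is nonempty by Lemma 1.

The upper semicontinuous function $\lambda L(\lambda,E)$ attains its maximum on $K$ at some point $(\lambda,E)$. The maximum is positive because $L>0$ on $\Omega$. By Lemma 3 this point lies in $\mathcal G$. Since $N$ is locally constant on $\mathcal G$, it lies in $\Omega$.

Maximality in $E$ gives $\partial_EL=0$ there. By Lemma 2,
$$\partial_\lambda(\lambda L)=L+\lambda\,\partial_\lambda L>0 .$$
This is compatible with maximality only if $\lambda=\lambda_1$. Thus $(\lambda_1,E)\in\Omega$, as required. ∎

## 4. Proof of Lemma 1: gaps open at small coupling

In this section constants may depend on $\alpha$ and $r$.

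Choose $\gamma=\pm(1-r)/2$ so that $2\gamma\equiv k\alpha \pmod 1$ for an integer $k\ge1$. Then $\sin2\pi\gamma\ne0$, and the density of states of the free operator satisfies $N_0(2\cos2\pi\gamma)=r$. Define bounded sequences $u^j$ and numbers $d_j$ by
$$u^j_n=e^{2\pi in(j\alpha-\gamma)},\qquad d_j=2\cos2\pi(j\alpha-\gamma).$$
Then
$$H_\lambda u^j=d_ju^j+\lambda(u^{j+1}+u^{j-1}),\qquad u^k=\overline{u^0}.$$
Since $\alpha$ is irrational, $d_j=d_0$ only for $j=0$ and $j=k$.

**An approximate solution.** Consider the tridiagonal matrix indexed by $-k\le j\le k-1$, with diagonal entries $d_j$ and off-diagonal entries $\lambda$. At $\lambda=0$ its eigenvalue $d_0$ is simple. For small $\lambda$ it therefore has an eigenvalue $E=E(\lambda)=d_0+O(\lambda)$, continuous in $\lambda$, with a real eigenvector $v$ normalized by $v_0=1$. Setting $v_k=v_{-k-1}=0$, we have
$$(E-d_j)v_j=\lambda(v_{j-1}+v_{j+1}),\qquad -k\le j\le k-1 .$$

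For $j\neq0$ the factor $E-d_j$ is bounded away from zero. Working inward from the two ends gives $|v_j|\asymp\lambda|v_{j-1}|$ for $0<j<k$, and $|v_j|\asymp\lambda|v_{j+1}|$ for $-k\le j<0$. Hence $|v_j|\asymp\lambda^{|j|}$ for $-k\le j<k$.

Put $f=\sum_jv_ju^j$ and $\mu=\lambda v_{k-1}$. Then $\mu$ is real and $|\mu|\asymp\lambda^k$. With errors measured in $\ell^\infty$, we have $f=u^0+O(\lambda)$ and
$$(H_\lambda-E)f=\mu u^k+\lambda v_{-k}u^{-k-1}=\mu\bar f+O(\lambda^{k+1}). \tag{3}$$

**The energy $E(\lambda)$ lies in a gap.** Let $\psi$ be real and finitely supported. Put $\eta=(H_\lambda-E)\psi$ and $w_n=\psi_nf_{n+1}-\psi_{n+1}f_n$. Using (3) in the first line,
$$\begin{aligned}
w_n-w_{n-1}&=\psi_n\big(\mu\bar f_n+O(\lambda^{k+1})\big)-\eta_nf_n,\\
w_n+w_{n-1}&=\psi_n(f_{n+1}-f_{n-1})-f_n(\psi_{n+1}-\psi_{n-1}).
\end{aligned}$$

Multiply these identities, sum over $n$, and take imaginary parts. The left side telescopes to zero. The terms $\mu|f_n|^2\psi_n(\psi_{n+1}-\psi_{n-1})$ are real and drop out. Also
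$$\bar f_n(f_{n+1}-f_{n-1})=-2i\sin2\pi\gamma+O(\lambda).$$
The Cauchy–Schwarz inequality now gives
$$2|\mu\sin2\pi\gamma|\,\|\psi\|_2^2\le C\lambda^{k+1}\|\psi\|_2^2+C\|\eta\|_2\|\psi\|_2 .$$
So $\|(H_\lambda-E)\psi\|_2\ge c\lambda^k\|\psi\|_2$ for small $\lambda>0$, with $c>0$. As $H_\lambda$ is real and self-adjoint, $E(\lambda)\notin\Sigma_\lambda$.

**The label.** Since $N$ is locally constant on $\mathcal G$, the number $N_\lambda(E(\lambda))$ is the same for all small $\lambda>0$. As $\lambda\to0$, the measures $dN_\lambda$ converge weakly to $dN_0$, which has no atoms. So this number equals $N_0(d_0)=r$. ∎

## 5. Proof of Lemma 2: summation by parts over a cone

Write $H=H_\lambda$. For $X\in\mathcal A$, set
$$W_{m,n}=e^{-\pi i\alpha mn}U^mV^n,\qquad \widehat X_{m,n}=\tau(XW_{m,n}).$$
The $W_{m,n}$ are orthonormal for the inner product $\tau(X^*Y)$, so $\widehat X\in\ell^2(\mathbb Z^2)$. This makes all sums below absolutely convergent. Let
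$$\chi_{m,n}=\begin{cases}1,&|n|>|m|,\\ 1/2,&|n|=|m|,\\ 0,&|n|<|m|.\end{cases}$$
By (2), it suffices to prove that $\tau(R)=0$ implies
$$\boxed{\ \lambda\,\tau(RB)\,\tau(R^2)=\sum_{m,n}\chi_{m,n}\,|\widehat R_{m,n}|^2\ } \tag{4}$$

**Two difference equations.** With $\omega=e^{\pi i\alpha}$, we have
$$U^{\pm1}W_{m,n}=\omega^{\pm n}W_{m\pm1,n},\qquad V^{\pm1}W_{m,n}=\omega^{\mp m}W_{m,n\pm1}.$$
Multiplication on the right obeys the same formulas with $\omega^{-1}$ in place of $\omega$.

Suppose $X$ commutes with $H$, and let $x=\widehat X$. Then $(\widehat{HX})_{m,n}$ equals both $\tau(XHW_{m,n})$ and $\tau(XW_{m,n}H)$. Averaging the two expressions gives $\widehat{HX}=Jx$, where
$$(Jx)_{m,n}=\cos(\pi\alpha n)(x_{m+1,n}+x_{m-1,n})+\lambda\cos(\pi\alpha m)(x_{m,n+1}+x_{m,n-1}).$$
Subtracting them gives
$$\sin(\pi\alpha n)(x_{m+1,n}-x_{m-1,n})=\lambda\sin(\pi\alpha m)(x_{m,n+1}-x_{m,n-1}). \tag{5}$$
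These equations also appear in [R, (2.1)].

**Green's identity.** The operator $J$ has the form $(Jx)_p=\sum_{p'\sim p}J_{pp'}x_{p'}$, with real symmetric weights on the edges of $\mathbb Z^2$. Hence, for $x,y\in\ell^2(\mathbb Z^2)$,
$$\sum_p\chi_p\big(x_p(Jy)_p-y_p(Jx)_p\big)=\sum_{\text{edges }\{p,p'\}}J_{pp'}(\chi_p-\chi_{p'})(x_py_{p'}-y_px_{p'}).$$

Along an edge, $|n|-|m|$ changes by $\pm1$. So $\chi_p\ne\chi_{p'}$ precisely when one endpoint lies on $\Gamma=\{|m|=|n|\}$, and the other endpoint then lies off $\Gamma$. Therefore
$$\sum_p\chi_p\big(x_p(Jy)_p-y_p(Jx)_p\big)=\sum_{p\in\Gamma}\big(x_p(Dy)_p-y_p(Dx)_p\big), \tag{6}$$
where $(Dx)_p=\sum_{p'\sim p}J_{pp'}(\tfrac12-\chi_{p'})x_{p'}$.

**Only the origin contributes.** If $|m|=|n|=s\ge1$, then
$$(Dx)_{m,n}=\tfrac12\cos(\pi\alpha s)\Big[\operatorname{sgn}(m)(x_{m+1,n}-x_{m-1,n})-\lambda\operatorname{sgn}(n)(x_{m,n+1}-x_{m,n-1})\Big].$$
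Since $\sin\pi\alpha s\ne0$, the bracket vanishes whenever $x$ satisfies (5). At the origin,
$$(Dx)_{0,0}=\tfrac12\big[x_{1,0}+x_{-1,0}-\lambda(x_{0,1}+x_{0,-1})\big].$$

Now let $x$ be the complex conjugate of $\widehat R$, and let $y=\widehat{R^2}$. Both satisfy (5), whose coefficients are real. The relations $(H-E)R=1$, $(H-E)R^2=R$ and $\tau(R)=0$ give
$$(J-E)x=\delta_{(0,0)},\qquad(J-E)y=\bar x,\qquad x_{0,0}=0,\qquad y_{0,0}=\tau(R^2).$$
The numbers $\tau(RA)$ and $\tau(RB)$ are real, and $\tau(RA)+\lambda\tau(RB)=1+E\tau(R)=1$. Thus
$$(Dx)_{0,0}=\tfrac12\big(\tau(RA)-\lambda\tau(RB)\big)=\tfrac12-\lambda\tau(RB).$$
Substituting in (6), we get
$$\sum_p\chi_p|x_p|^2-\tfrac12\tau(R^2)=-\tau(R^2)\big(\tfrac12-\lambda\tau(RB)\big).$$
This is (4). ∎

## 6. Proof of Lemma 3: the exponent vanishes on the spectrum

We show that the operator and its dual cannot both have a positive exponent at an energy in the spectrum. The use of Cramer's rule below is standard in localization theory. Normalizing a bounded solution, truncating it and passing to the dual equation are devices from [AJ2].

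**Lemma 4.** *Suppose $L(\lambda,E)>0$. There are $\kappa>0$, numbers $K_n=e^{o(n)}$, and closed arcs $I_n\subset\mathbb R/\mathbb Z$ of length $1/(50n)$, for $n\ge1$, such that*
$$\max_{|j|\le n}|\psi_j|\le K_n\Big(\|(H_{\lambda,\theta}-E)\psi\|_\infty+e^{-\kappa n}\|\psi\|_\infty\Big)$$
*for all $\theta\in I_n$ and $\psi\in\ell^\infty(\mathbb Z)$.*

*Proof.* By subadditivity, $n^{-1}\log\max_\theta\|T_n(\theta)\|$ converges to its infimum $\kappa$. The Thouless formula gives $\kappa\ge L(\lambda,E)>0$.

Let $P_s(\theta)$ be the determinant of $E-H_{\lambda,\theta}$ restricted to $[0,s-1]$, with $P_0=1$. It is a trigonometric polynomial of degree at most $s$. For $s\geq2$,
$$T_s(\theta)=\begin{pmatrix}P_s(\theta)&-P_{s-1}(\theta+\alpha)\\P_{s-1}(\theta)&-P_{s-2}(\theta+\alpha)\end{pmatrix}.$$
Hence $\|P_t\|_\infty\le e^{\kappa t+o(n)}$ uniformly for $0\le t\le7n$. Also, some $s\in\{4n+1,4n+2,4n+3\}$ has $\|P_s\|_\infty\ge\frac12e^{\kappa s}$.

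By Bernstein's inequality $\|P_s'\|_\infty\le2\pi s\|P_s\|_\infty$, we have $|P_s|\ge\frac14e^{\kappa s}$ on an arc of length $1/(2\pi s)\ge1/(50n)$. Choose $I_n$ so that $I_n-2n\alpha$ lies in that arc.

Let $\theta\in I_n$ and $[a,b]=[-2n,s-1-2n]$. The restriction of $H_{\lambda,\theta}-E$ to $[a,b]$ has a symmetric inverse $G$. For $a\le i\le j\le b$, Cramer's rule gives
$$|G_{ij}|=\frac{|P_{i-a}(\theta+a\alpha)\,P_{b-j}(\theta+(j+1)\alpha)|}{|P_s(\theta+a\alpha)|}\le e^{-\kappa|i-j|+o(n)} .$$
With $\eta=(H_{\lambda,\theta}-E)\psi$, we have for $j\in[a,b]$
$$\psi_j=\sum_{i=a}^bG_{ji}\eta_i-G_{ja}\psi_{a-1}-G_{jb}\psi_{b+1}.$$
If $|j|\le n$, then $j$ is at distance at least $n$ from both $a$ and $b$. The claim follows. ∎

*Proof of Lemma 3.* Suppose that $0<\lambda\le1$, $E\in\Sigma_\lambda$ and $L(\lambda,E)>0$. By (1), $L(1/\lambda,E/\lambda)>0$ as well. Lemma 4 gives data $\kappa,K_n,I_n$ for $(\lambda,E)$, and data $\kappa',K_n',I_n'$ for $(1/\lambda,E/\lambda)$.

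Let $q\to\infty$ through the denominators of reduced fractions $p/q$ with $|\alpha-p/q|<q^{-2}$. Comparison with the rotation by $p/q$ shows that
$$\text{any $q$ consecutive points of an orbit }x+j\alpha\text{ meet every closed arc of length }3/q. \tag{7}$$
Below, $c>0$ is independent of $q$ and may decrease from line to line.

**Step 1: a bounded approximate solution.** For $\varepsilon>0$, the resolvent $Q=(H_\lambda-E-i\varepsilon)^{-1}$ has norm $1/\varepsilon$ and a symmetric matrix. By the Schur test, $\sup_i\sum_j|Q_{ij}|\ge1/\varepsilon$. So there is a finitely supported $f$ with $\|f\|_\infty\le1$ such that $\psi=Qf\in\ell^2$ has $\|\psi\|_\infty\ge1/(2\varepsilon)$. Then
$$\|(H_\lambda-E)\psi\|_\infty=\|f+i\varepsilon\psi\|_\infty\le3\varepsilon\|\psi\|_\infty .$$

Take $3\varepsilon=e^{-q}$, translate a maximum of $|\psi|$ to the origin, and normalize. We obtain $\theta$ and $\psi$, depending on $q$, with
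$$\psi_0=\|\psi\|_\infty=1,\qquad\|(H_{\lambda,\theta}-E)\psi\|_\infty\le e^{-q}.$$

**Step 2: truncation.** Let $n=\lfloor q/150\rfloor$, so that $|I_n|\ge3/q$. By (7) there are integers $a\in[-q,-1]$ and $b\in[1,q]$ such that $\theta+a\alpha$ and $\theta+b\alpha$ lie in $I_n$.

Apply Lemma 4 to the translates of $\psi$ by $a$ and by $b$. For large $q$, it shows that $|\psi_j|\le e^{-cq}$ whenever $j$ is within distance $1$ of $a$ or $b$. Hence $\varphi=\mathbf 1_{[a,b]}\psi$ has a residual $\rho=(H_{\lambda,\theta}-E)\varphi$ with
$$\|\rho\|_1\le e^{-cq}.$$
Put $F(x)=\sum_j\varphi_je^{2\pi ijx}$. This trigonometric polynomial has degree at most $q$ and mean $1$. So $M=\|F\|_\infty\ge1$.

**Step 3: the dual equation.** For real $x$, let $g_m=e^{2\pi im\theta}F(x+m\alpha)$. Then $\|g\|_\infty\le M$, and direct substitution gives
$$\big((\lambda H_{1/\lambda,x}-E)g\big)_m=\sum_j\rho_j\,e^{2\pi i(m\theta+jx+jm\alpha)} .$$
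Apply Lemma 4 to $(1/\lambda,E/\lambda)$ at scale $q$. Uniformly for $x\in I_q'$ and $|m|\le q$,
$$\frac{|F(x+m\alpha)|}{M}\le K_q'\big(\lambda^{-1}e^{-cq}+e^{-\kappa'q}\big)\longrightarrow0 . \tag{8}$$

**Step 4: a contradiction.** Choose a real $x_0$ with $|F(x_0)|=M$, and set
$$\Phi_q(z)=M^{-1}F(x_0+z/q).$$
Then $\Phi_q$ is entire and $|\Phi_q(0)|=1$. Since $F$ has degree at most $q$, the maximum principle gives $|\Phi_q(z)|\le e^{2\pi|\operatorname{Im}z|}$.

By (7), one of the arcs $I_q'+m\alpha$ with $0\le m<q$ has its centre within $3/(2q)$ of $x_0$. By (8), $\Phi_q$ is therefore uniformly $o(1)$ on some interval of length $1/50$ inside $[-2,2]$.

Pass to a subsequence along which these intervals converge and, by Montel's theorem, $\Phi_q$ converges locally uniformly. The limit is an entire function that vanishes on an interval and has modulus $1$ at the origin. This is impossible. ∎

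This proves Lemma 3 and completes the proof of the theorem.
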